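\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\BBB}{\mathscr{B}}
\newcommand{\CCC}{\mathscr{C}}
\newcommand{\GGG}{\mathscr{G}}
\newcommand{\LLL}{\mathscr{L}}
\newcommand{\VVV}{\mathscr{V}}
\newcommand{\YYY}{\mathscr{Y}}
\newcommand{\ZZZ}{\mathscr{Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\Abar}{\overline{\mathscr{A}}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}

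\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\newtheorem{IntroCorollary}[IntroTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{IntroConjecture}[IntroTheorem]{Conjecture}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title[Segre classes and the geometric Lehmer conjecture]
{Segre classes of Hodge bundles and applications to the
geometric Lehmer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geometric Bogomolov conjecture is now a theorem, but it does not tell how
small a non-zero canonical height can be. The optimal answer is predicted by
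the Lehmer conjecture of David and Hindry: the height of a point which
generates an abelian variety should be at least a constant divided by its
obstruction index. We prove this, with no logarithmic loss, for every simple
abelian variety of dimension $g$ having at least $2g$ moduli over a function
field of characteristic zero. Nothing is assumed on the reduction, the
endomorphisms or the monodromy. With $g+1$ moduli we obtain Lehmer's
inequality with exponent one.

The difficulty lies at the degenerate places, where canonical intersection
numbers stop being integers. We restore integrality by multiplying with a Segre
class of the Hodge bundle which vanishes on the degenerate locus, and we show
by the mixed Ax--Schanuel theorem that the resulting integers are not zero.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background and results}

Throughout this paper, $k$ is an algebraically closed field of characteristic
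zero, $\mathfrak{B}$ is a normal projective variety of dimension $m\geq1$ over
$k$ with an ample line bundle $\mathcal{H}$, and $K=k(\mathfrak{B})$. We
consider an abelian variety $A$ of dimension $g\geq 1$ over $K$, an even ample
line bundle $L$ on it, and the canonical height $\hat h_L$ on $A(\Kbar)$
determined by these data. ``Simple'' always means simple over $\Kbar$.

The geometric Bogomolov conjecture, modelled on the theorem of Ullmo
\cite{ullmo} and Zhang \cite{zhang}, asserts that the points of height at most
$\epsilon$ on a non-special subvariety $X$ are not dense in $X$ when $\epsilon$
is small. Gubler \cite{gubler} proved it in the presence of a totally
degenerate place, and Yamaki \cite{yamaki} reduced it to nowhere degenerate
abelian varieties. It was then proved in characteristic zero by Gao--Habegger
\cite{GH} and Cantat--Gao--Habegger--Xie \cite{CGHX}, and in general by
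Xie--Yuan \cite{XY}. Lin--Lu--Yap \cite{LLY} have recently obtained a height
gap which is uniform in the degree.

These theorems do not give the true size of $\epsilon$, they allow an
exceptional subset of $X$, and they give no information when $X$ is a point.
All three questions are addressed by the Lehmer problem. We say that
$x\in A(\Kbar)$ \emph{generates} $A$ if it lies in no proper torsion subvariety
of $A_{\Kbar}$. The \emph{obstruction index} of $x$ is
\[
\delta_L(x):=\min_V\,(\deg_L V)^{1/\codim V},
\]
where $V$ runs through the integral closed $K$-subschemes $V\subsetneq A$
containing $x$. In particular $\delta_L(x)\leq[K(x):K]^{1/g}$. David and Hindry
formulated the following statement over number fields.

\begin{IntroConjecture}[cf.\ Conjecture 1.4 in \cite{DH}]\label{conj}
Assume that $A$ has trivial $\Kbar/k$-trace. Then there exists $c>0$ such that
every $x\in A(\Kbar)$ which generates $A$ satisfies
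\[
\hat h_L(x)\geq\frac{c}{\delta_L(x)}\geq\frac{c}{[K(x):K]^{1/g}}.
\]
\end{IntroConjecture}

Division points show that this would be optimal (cf.\
Remark~\ref{rem:optimal}). Over number fields, Masser \cite{masser} gave a
lower bound polynomial in $D:=[K(x):K]$, and David and Hindry \cite{DH} reached
$D^{-1/g}$ up to logarithms for abelian varieties with complex multiplication.
Over function fields, Hindry and Silverman \cite{HS} obtained $cD^{-2}$ for
elliptic curves, Looper and Silverman \cite{LS} extended their method to a part
of the height on abelian surfaces, and Looper \cite{looper} proved a polynomial
bound in every dimension, whose exponent grows with $g$.

Our results are expressed by the number of moduli. For an abelian variety $A'$
over $\Kbar$, let $\Var(A')$ be the least transcendence degree over $k$ of a
field of definition of $A'$. We define the \emph{excess} of $A$ by
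\[
\ex(A):=\min_{A'}\,\bigl(\Var(A')-\dim A'\bigr),
\]
where $A'$ runs through the non-zero quotients of $A_{\Kbar}$. If $A$ is
simple, then $\ex(A)=\Var(A)-g$.

\begin{IntroTheorem}[cf.\ Theorem~\ref{thm:main}]\label{intro:main}
Conjecture~\ref{conj} holds for $A$ if $\ex(A)\geq g$. In particular, it holds
for every simple abelian variety with $\Var(A)\geq 2g$.
\end{IntroTheorem}

Thus the conjecture holds over any subvariety of dimension at least $2g$ of the
moduli space of abelian varieties, as soon as the generic fiber is simple. This
covers the generic principally polarized abelian variety and the generic
Jacobian for $g\geq3$, and it applies equally to families with extra
endomorphisms or small monodromy. If $A$ is simple and extends to an abelian
scheme over a projective base, then $g$ moduli are enough. With fewer moduli we
have the following.

\begin{IntroTheorem}[cf.\ Theorem~\ref{thm:degree}]\label{intro:degree}
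For $x\in A(\Kbar)$, let $g(x)$ be the dimension of the smallest torsion
subvariety containing $x$.
\begin{enumerate}
\item If $\ex(A)\geq1$, then there exists $c>0$ such that every non-torsion
point $x$ satisfies
$\hat h_L(x)\geq c\,[K(x):K]^{-1/\min\{g(x),\,\ex(A)\}}$.
\item If $\Var(A')>\dim A'$ for each simple factor $A'$ of $A_{\Kbar}$, then
there exists $c>0$ such that every non-torsion point $x$ satisfies
$\hat h_L(x)\geq c/[K(x):K]$.
\end{enumerate}
\end{IntroTheorem}

Theorem~\ref{intro:main} gives a form of the geometric Bogomolov conjecture in
which the dependence on the degree is optimal and the exceptional points are
identified.

\begin{IntroCorollary}\label{intro:bogomolov}
Let $A$ be simple with $\Var(A)\geq2g$. Then there exists $c>0$ with the
following property: for every integral closed $K$-subscheme $X\subsetneq A$,
\[
\bigl\{x\in X(\Kbar)\bigm|\hat h_L(x)<c\,(\deg_LX)^{-1/\codim X}\bigr\}
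\]
is a finite set of torsion points.
\end{IntroCorollary}

We do not prove Conjecture~\ref{conj} in general. Our hypotheses force
$\mathfrak{B}$ to have large dimension, and we obtain nothing for a degenerating
family over a curve (cf.\ Remark~\ref{rem:limit}).

\subsection{Idea of the proof}

Suppose first that $A$ and $L$ extend to an abelian scheme $\AAA$ and a
rigidified line bundle $\LLL$ over a projective base with an ample class $H$. A
point $x$ of degree $D$ spreads out to a multisection $\CCC$, and Siu's
inequality gives
\[
\LLL^g\cdot H^{m-g}\cdot\CCC\leq \mathrm{const}\cdot D\,\hat h_L(x)^g .
\]
The left-hand side is an integer. It is positive when the Betti map of $\CCC$ is
a submersion at some point, a condition studied by Andr\'e--Corvaja--Zannier
\cite{ACZ} and Gao \cite{gaobetti}. The bound $D^{-1/g}$ follows.

At a degenerate place, the canonical intersection numbers receive contributions
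from the tropicalization of $x$, and no integrality remains. So the places
which drive the argument of \cite{yamaki} are the obstacle here. To remove
them, let $r\leq g$ be the generic rank of the Kodaira--Spencer map evaluated
at one vector. We show that the $r$-th Segre class of the Hodge bundle vanishes
on the degenerate locus (Proposition~\ref{prop:vanishing}). After
multiplication by this class, the abelian scheme over the open locus of good
reduction behaves like a complete variety: it carries intersection numbers
$\langle\ \rangle$ which are integers and are non-negative on effective cycles.
For the universal family the class is $\lambda_g$, whose vanishing on the
boundary and whose use as an evaluation map are due to
Canning--Molcho--Oprea--Pandharipande \cite{CMOP}, following the
$\lambda_g$-pairing on the moduli of curves of compact type.

The Segre class is represented by the top non-zero power of a degenerate
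curvature form, of the kind used by Mok \cite{mok87}. Hence
$\langle\LLL^gH^j\rangle_{\YYY}$ is positive for a subvariety $\YYY$ provided
that the Betti map is still a submersion along the kernel of that form. We
prove this in Proposition~\ref{prop:rank} by adapting Gao's use of the mixed
Ax--Schanuel theorem \cite{gaoAS,gaobetti}. The outcome is the inequality
$\langle\LLL^gH^j\rangle_{\YYY}\geq1$, valid for subvarieties of every
dimension and degree through a generating point (Theorem~\ref{thm:gap}).

To reach the obstruction index, we deduce that a non-zero section of
$a\LLL+bH$ vanishes at a generating point to order at most a constant times
$b$, \emph{however large $a$ is} (Theorem~\ref{thm:mult}). The deduction uses a
chain of multiplicity loci, as in Philippon's zero estimate \cite{philippon}
and Faltings' product theorem \cite{faltings}. On the other hand, if
$\delta_L(x)\hat h_L(x)$ is small, then a count of dimensions on the graph of
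$[n]$, the stretched embedding of \cite{DH}, produces a section violating this
bound.

\subsection{Organization}

Models, heights and the two curvature forms are set up in \S\,\ref{sec:prelim}.
The intersection numbers are constructed in \S\,\ref{sec:segre}, and their
positivity is proved in \S\,\ref{sec:gap}. The upper and lower bounds for
multiplicities occupy \S\,\ref{sec:mult}. We prove the main results in
\S\,\ref{sec:main} and close with examples in \S\,\ref{sec:examples}.

\section{Preliminary}\label{sec:prelim}

\subsection{Convention and reductions}

Line bundles are written additively, and pull-backs from the base are often
omitted from the notation.

Heights, degrees, the excess, and the property of generating $A$ do not change
under an extension of algebraically closed constant fields. The data
$(\mathfrak{B},\mathcal{H},A,L)$ descend to a countable algebraically closed
field $k_0$, which we embed in $\CC$ once and for all. A point $x$ and a
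subvariety $V\ni x$ descend to a countable algebraically closed extension of
$k_0$, and the embedding extends to that field. We may therefore assume
$k=\CC$.

A finite extension of $K$ multiplies $\hat h_L$ by a constant and increases
neither $[K(x):K]$ nor $\delta_L(x)$. Replacing $L$ by $3L$ changes $\hat h_L$
and $\delta_L$ by bounded factors. So we may assume that $L$ is three times an
even ample line bundle, that $A$ has a level structure of level at least $3$,
and that all endomorphisms of $A_{\Kbar}$ are defined over $K$.

\subsection{Models and heights}\label{subsec:models}

By Gabber's lemma \cite{deligne} and resolution of singularities, after a
further finite extension of $K$ (and normalization of $\mathfrak B$ in it),
there exist a smooth projective variety $\Sbar$ with a birational morphism to
$\mathfrak{B}$ and a semiabelian scheme $\GGG\to\Sbar$ with generic fiber $A$.
Let $S\subset\Sbar$ be the set of \emph{all} points with abelian fiber, and let
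$\pi:\AAA\to S$ be the restriction of $\GGG$. We may assume that
$\Delta:=\Sbar\setminus S$ is a simple normal crossing divisor. We say that $A$
has a \emph{complete model} if one can arrange $\Delta=\emptyset$, and in that
case we do so.

Let $\LLL$ be the extension of $L$ to $\AAA$ which is trivial along the zero
section. It is relatively very ample and $[n]^*\LLL\cong n^2\LLL$. For a
sufficiently positive very ample line bundle $H_0$ on $\Sbar$, sections of
$\LLL+H_0$ give a closed immersion $\AAA\to\PP^N\times S$. Let $\Abar$ be the
closure of $\AAA$ in $\PP^N\times\Sbar$, and put
\[
H:=2H_0,\qquad M:=(\OO(1)+H_0)|_{\Abar}.
\]
Then $M$ is very ample, $M-\frac12H$ is nef, and $M|_{\AAA}=\LLL+H$.

For $n\geq1$, let $\Abar_n\subset\Abar\times_{\Sbar}\Abar$ be the closure of the
graph of $[n]$, with its reduced structure. Its restriction over $S$ is
identified with $\AAA$, and we still write $\pi$ for its projection to $\Sbar$.
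Let $M_1$ and $M_n$ be the pull-backs of $M$ by the two projections, so that
$M_n|_{\AAA}=n^2\LLL+H$.

For $x\in A(\Kbar)$ of degree $D$, with closure $\CCC$ in $\Abar$, put
\[
h(x):=\frac1D\,M\cdot H^{m-1}\cdot\CCC .
\]
This is a Weil height for $L$ with respect to $(\Sbar,H)$. Let $\hat h$ be the
associated canonical height, and fix $c_0$ with $|h-\hat h|\leq c_0$. If
$\CCC_n$ is the closure of $x$ in $\Abar_n$, the projection formula gives
\begin{equation}\label{eq:height}
M_n\cdot H^{m-1}\cdot\CCC_n=D\,h(nx).
\end{equation}
The pull-back of $\mathcal{H}$ to $\Sbar$ is nef and big, so $l\mathcal{H}-H$ is
effective for some $l\geq1$. Replacing the factors $H$ by $l\mathcal{H}$ one at
a time, we get
$M\cdot H^{m-1}\cdot\CCC\leq l^{m-1}M\cdot\mathcal{H}^{m-1}\cdot\CCC$, and hence
$\hat h\leq l^{m-1}\hat h_L$. It is thus enough to bound $\hat h$ from below.

Let $\partial_1,\dots,\partial_g$ be a basis of the invariant vector fields on
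$A$ over $K$. The sheaf of $\OO_{\Sbar}$-derivations of $\OO_{\Abar}$ is
coherent. Hence there are an integer $c_1\geq1$ and a non-zero section
$f_0\in H^0(\Sbar,c_1H)$ such that each $\nabla_i:=f_0\partial_i$ extends to an
$\OO_{\Sbar}$-linear derivation $\OO_{\Abar}\to\OO_{\Abar}(c_1H)$. The
derivation $(\nabla_i,n\nabla_i)$ of the fiber product is tangent to the graph
of $[n]$, so it preserves the ideal of $\Abar_n$. It follows that $\nabla_i$
extends to a derivation
\begin{equation}\label{eq:derivation}
\nabla_i:\OO_{\Abar_n}\to\OO_{\Abar_n}(c_1H),
\end{equation}
with $c_1$ independent of $n$. For a multi-index $I$ we write $\nabla^I$ for
the corresponding composite.

\subsection{Betti forms and Segre forms}\label{subsec:forms}

Consider a polarized abelian scheme of relative dimension $g$ over a smooth
complex variety $T^\circ$. Locally on $T^\circ$ it is given by a holomorphic
period matrix $\tau$ with values in the Siegel space $\mathfrak{H}_g$. We write
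the coordinate on the universal cover $\CC^g$ of a fiber as $z=w'+\tau w$, where
$w,w'\in\RR^g$ are the \emph{Betti coordinates}. Put
$\Omega:=(\operatorname{Im}\tau)^{-1}$. The Hodge metric on the Lie algebra is
$\|\ell\|^2={}^t\bar\ell\,\Omega\,\ell$. For $v\in\CC^g$, we define two
$\CC^g$-valued $(1,0)$-forms by
\[
\alpha_v:=d\tau\cdot v,\qquad \xi:=dz-d\tau\cdot w=dw'+\tau\,dw .
\]
The \emph{Betti form} $\omega:=\sqrt{-1}\;{}^t\xi\wedge\Omega\,\bar\xi$ is a
globally defined semipositive $(1,1)$-form on the total space. Its kernel is
$\Ker\xi$, and $[n]^*\omega=n^2\omega$ (see \cite[\S\,2]{DGH}).

The form $\alpha_v$ is the Kodaira--Spencer map evaluated at a vector. We call
the maximum of $\rk\alpha_v$, over all $v$ and all points of $T^\circ$, the
\emph{Segre rank} of the family. It is at most $g$, it does not depend on the
polarization, and it is invariant under isogenies and dominant base changes. By
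analyticity it is attained in every non-empty open subset of $T^\circ$.

Let $E$ be the Hodge bundle, the dual of the Lie algebra. Let
$p:\PP\to T^\circ$ be the bundle of lines in the Lie algebra, and let $\gamma$
be the first Chern form of $\OO_{\PP}(1)$ for the Hodge metric.

\begin{Lemma}\label{lem:levi}
The form $\gamma$ is semipositive. At a point $[\ell]\in\PP$, the projection
$p$ maps its kernel isomorphically onto $\Ker\alpha_v$, where
$v=\Omega\bar\ell$. In particular $\gamma$ has rank $g-1+\rk\alpha_v$ there.
\end{Lemma}

\begin{proof}
The form $\gamma$ is a positive multiple of the Levi form of $\log\|\ell\|^2$.
Along the line $(\tau+t\dot\tau,\ell+t\dot\ell)$, the matrix
$\operatorname{Im}\tau$ is increased by $tP+\bar t\bar P$, where
$P:=\dot\tau/(2\sqrt{-1})$. Put $\ell':=\dot\ell-P\Omega\ell$. In the expansion
of the squared norm, the coefficient of $t$ is ${}^t\bar\ell\,\Omega\,\ell'$ and
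that of $t\bar t$ is $\|\ell'\|^2+\|Pv\|^2$. The Levi form is therefore
\[
\bigl(\|\ell'_{\perp}\|^2+\|Pv\|^2\bigr)/\|\ell\|^2,
\]
where $\ell'_\perp$ is the component of $\ell'$ orthogonal to $\ell$. It
vanishes if and only if $\dot\tau v=0$ and
$\dot\ell\equiv P\Omega\ell \bmod \CC\ell$.
\end{proof}

The \emph{Segre form} $\sigma_j:=p_*\gamma^{g-1+j}$ is the polynomial in the
Chern forms of $E$ which defines the Segre class
$s_j(E):=p_*c_1(\OO_{\PP}(1))^{g-1+j}$ (see \cite[Proposition~6]{mourougane}).
By Lemma~\ref{lem:levi}, it vanishes when $j$ exceeds the Segre rank, and any
product of top degree of $\sigma_j$ with semipositive $(1,1)$-forms is
non-negative. At the boundary we use the following theorem.

\begin{Theorem}[{\cite[Theorems 1.4 and 3.1]{mumford}, \cite[\S\,5]{kollar},
\cite[\S\,5]{CKS}}]\label{thm:chernweil}
Let $T$ be a smooth complex projective variety. Consider a semiabelian scheme
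over $T$ which is a polarized abelian scheme over the complement $T^\circ$ of a
simple normal crossing divisor, and let $E$ be its Hodge bundle on $T$. Then
every polynomial in the Chern forms of the Hodge metric on $T^\circ$ is locally
integrable on $T$. It defines a closed current, whose class is the same
polynomial in the Chern classes of $E$.
\end{Theorem}

Here $E$ is the canonical extension of $E|_{T^\circ}$, by
\cite[Chapter~VI]{FC}.

\section{Segre classes and the degenerate locus}\label{sec:segre}

From now on $E$ is the Hodge bundle of $\GGG\to\Sbar$. We let $r$ be the Segre
rank of $\AAA\to S$ if $\Delta\neq\emptyset$, and we put $r:=0$ if
$\Delta=\emptyset$.

\subsection{Vanishing on the boundary}

\begin{Proposition}\label{prop:vanishing}
The class $s_r(E)$ has degree zero on every $r$-dimensional closed subvariety
of $\Delta$.
\end{Proposition}

\begin{proof}
Let $\Delta_0$ be a component of $\Delta$. It is smooth and projective, and we
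show that $s_r(E)$ vanishes in $H^{2r}(\Delta_0,\QQ)$. It is enough to do so
after pulling back by a generically finite surjection $T\to\Delta_0$, with $T$
smooth and projective.

The generic fiber of $\GGG_T$ is an extension of an abelian variety of dimension
$g'<g$ by a torus, which we may assume to be split. By
\cite[Proposition~I.2.9]{FC}, the torus extends to a closed split subtorus of
$\GGG_T$. The quotient $\GGG'$ is a semiabelian scheme, and after blowing up $T$
it satisfies the hypothesis of Theorem~\ref{thm:chernweil}. Its Hodge bundle
$E'$ fits in an exact sequence
\[
0\to E'\to E|_T\to\OO_T^{\,g-g'}\to0,
\]
so $s_r(E|_T)=s_r(E')$. Let $r'$ be the Segre rank of $\GGG'$ over its abelian
locus, with $r'=0$ if $g'=0$. By Theorem~\ref{thm:chernweil}, it suffices to
show that $r>r'$.

Take coordinates $(q,t)$ near a general point of $\Delta_0=\{q=0\}$. By the
nilpotent orbit theorem \cite{schmid}, in a suitable rational symplectic basis
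the period matrix of $\AAA$ has the form
\[
\tau(q,t)=\frac{\log q}{2\pi\sqrt{-1}}
\begin{pmatrix}0&0\\0&N_0\end{pmatrix}+\tau_0(q,t).
\]
Here $N_0$ is positive definite of size $g-g'$, the matrix $\tau_0$ is
holomorphic across $q=0$, and the upper left block $\tau'(t)$ of $\tau_0(0,t)$
is a period matrix of the abelian part, up to isogeny. Thus $\alpha_v$ extends
holomorphically to the bundle spanned by $q\partial_q$ and the
$\partial_{t_i}$.

Choose $t$ and $v'\in\CC^{g'}$ such that $d\tau'\cdot v'$ has rank $r'$ at $t$.
Let $v=(v',v'')$ with $v''\neq0$ small. At $(0,t)$, the first $g'$ components of
the vectors $\alpha_v(\partial_{t_i})$ span a space of dimension at least $r'$,
whereas
\[
\alpha_v(q\partial_q)=(0,N_0v'')/(2\pi\sqrt{-1})\neq0 .
\]
Hence $\rk\alpha_v\geq r'+1$ at $(0,t)$, and also at the nearby points with
$q\neq0$. This gives $r>r'$.
\end{proof}

\subsection{Intersection numbers on the abelian locus}

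The sequence $\CH_r(\Delta)\to\CH_r(\Sbar)\to\CH_r(S)\to0$ is exact. By
Proposition~\ref{prop:vanishing}, the degree of $s_r(E)$ therefore induces a
homomorphism $\varepsilon:\CH_r(S)\to\ZZ$. Since $\pi:\AAA\to S$ is proper, the
following definition makes sense.

\begin{Definition}
For a cycle $\YYY$ of dimension $d\geq r$ on $\AAA$ and line bundles
$N_1,\dots,N_{d-r}$ on $\AAA$, we put
\[
\langle N_1\cdots N_{d-r}\rangle_{\YYY}:=
\varepsilon\bigl(\pi_*(c_1(N_1)\cdots c_1(N_{d-r})\cap\YYY)\bigr)\in\ZZ .
\]
\end{Definition}

These numbers are multilinear, and they depend only on the rational equivalence
class of $\YYY$ in $\AAA$. Let $\eta$ be a K\"ahler form on $\Sbar$ in the class
of $H$, and let $\phi$ be a Fubini--Study form on $\Abar$ in the class of $M$.

\begin{Lemma}\label{lem:numbers}
Let $\YYY\subset\AAA$ be a closed subvariety, and let $i,j\geq0$ satisfy
$i+j=\dim\YYY-r$.
\begin{enumerate}
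\item For every $n\geq1$, we have
$\displaystyle\langle(n^2\LLL+H)^iH^j\rangle_{\YYY}
=\int_{\YYY}\sigma_r\wedge[n]^*\phi^i\wedge\eta^j$.
\item We have $\langle\LLL^iH^j\rangle_{\YYY}\geq0$.
\item If $\YYY=\AAA$ and $i\neq g$, then $\langle\LLL^iH^j\rangle_{\AAA}=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $T$ be a resolution of the closure of $\YYY$ in $\Abar_n$ on which the
inverse image of $\Delta$ is a simple normal crossing divisor. The push-forward
of $M_n^iH^j\cap[T]$ to $\Sbar$ restricts on $S$ to
$\pi_*((n^2\LLL+H)^iH^j\cap\YYY)$. So the left-hand side is the intersection
number $s_r(E)\cdot M_n^i\cdot H^j$ on $T$. The form $[n]^*\phi$ extends to a
smooth form on $T$ in the class of $M_n$, and Theorem~\ref{thm:chernweil} for
$\GGG_T$ gives the equality.

(2) The integral in (1) is non-negative. Divide by $n^{2i}$ and let
$n\to\infty$.

(3) We have $\pi_*[n]^*=n^{2g}\pi_*$ on the Chow groups of $\AAA$. Hence
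$n^{2i}\langle\LLL^iH^j\rangle_{\AAA}=n^{2g}\langle\LLL^iH^j\rangle_{\AAA}$ for
all $n$.
\end{proof}

\section{Positivity of the intersection numbers}\label{sec:gap}

In this section, $Y\subset A$ is an integral closed $K$-subscheme containing a
point which generates $A$, and $\YYY$ is its closure in $\AAA$. We put
\begin{equation}\label{eq:kappa}
\kappa:=\min\{g,\ \ex(A)+g-r\}.
\end{equation}
Since $r\leq g$, we have $\kappa\geq\min\{g,\ex(A)\}$.

\subsection{The mixed Ax--Schanuel theorem}

Let $\mathfrak{A}$ be the universal abelian scheme with the polarization type
and level of $\AAA$, and let $u:\CC^g\times\mathfrak{H}_g\to\mathfrak{A}$ be its
uniformization, which is a local isomorphism. Zariski closures upstairs are
taken in the affine space of pairs $(z,\tau)$. A closed subvariety
$W\subset\mathfrak{A}$ is \emph{bi-algebraic} if an irreducible analytic
component of $u^{-1}(W)$ has the same dimension as its Zariski closure. These
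are the weakly special subvarieties. In particular, the components of
$u^{-1}(W)$ are orbits of real Lie groups; they are complex manifolds, each open
in its Zariski closure.

\begin{Theorem}[{Gao; \cite[Theorem~1.1]{gaoAS} and
\cite[Proposition~1.1]{gaoAPZ}}]\label{thm:AS}
Let $Z$ be a connected locally closed complex submanifold of
$\CC^g\times\mathfrak{H}_g$, and let $W$ be the smallest bi-algebraic subvariety
containing $u(Z)$.
\begin{enumerate}
\item We have $\dim Z^{\Zar}+\dim u(Z)^{\Zar}\geq\dim Z+\dim W$.
\item There is a finite cover $W_0'$ of the image of $W$ in the moduli space
such that $W$ is the image of $\BBB'+\varsigma+\varsigma_0$. Here $\BBB'$ is an
abelian subscheme of $\mathfrak{A}_{W_0'}$, $\varsigma$ is a torsion section,
and $\varsigma_0$ is a constant section of a constant abelian subscheme.
\end{enumerate}
\end{Theorem}

In \cite{gaoAS}, (1) is stated for closed irreducible analytic sets. The form
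above follows on applying it to a component of
$Z^{\Zar}\cap u^{-1}(u(Z)^{\Zar})$ containing $Z$.

\subsection{The Betti map along the kernel of the Segre form}

\begin{Proposition}\label{prop:rank}
There exist $v\in\CC^g$ and a smooth point $y\in\YYY$, at which
$\pi|_{\YYY}$ is a submersion, such that on $T_y\YYY$ we have
\[
\rk\alpha_v=r\qquad\text{and}\qquad\rk(\alpha_v,\xi)\geq r+\kappa .
\]
\end{Proposition}

\begin{proof}
\emph{Step 1. The choice of $y$.}
Let $\YYY'\subset\mathfrak{A}$ be the Zariski closure of the image of $\YYY$
under the modular map. Take a small ball $U$ in the smooth locus of $\YYY$ on
which $\pi$ is a submersion and the modular map is a submersion onto an open
subset of the smooth locus of $\YYY'$. Lift this open subset to a submanifold
$U'\subset\CC^g\times\mathfrak{H}_g$, and let $\iota:U\to U'$ be the resulting
submersion. Fix $v$ such that $\alpha_v$ has generic rank $r$ on $U$, taking
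$v=0$ if $r=0$. The real analytic map $\Phi:=(\tau v,w,w')$ on $U'$ satisfies
$\Ker d\Phi=\Ker(\alpha_v,\xi)$.

There are countably many abelian subvarieties $B\subsetneq A$. Each extends to
an abelian subscheme $\BBB\subset\AAA$, and a polarization of $\AAA/\BBB$ gives
a morphism $q_B$ from $S$ to a coarse moduli space, whose image has dimension
$\Var(A/B)$. By Baire's theorem we can choose $y\in U$, with images
$s:=\pi(y)$ and $y':=\iota(y)$, such that:
\begin{enumerate}
\item[(a)] $\alpha_v$ has rank $r$ at $y$, and $d\Phi$ has constant rank near
$y'$;
\item[(b)] every abelian subvariety of $\AAA_s$ other than $\AAA_s$ is the fiber
of one of the $\BBB$;
\item[(c)] $y$ lies in none of the subsets $\BBB+\AAA[n]$, $n\geq1$;
\item[(d)] each $q_B\circ\pi|_{U}$ has rank $\Var(A/B)$ at $y$.
\end{enumerate}
For (c) we have used that $Y$ contains a generating point. By (b) and (c), the
point $y$ lies in no proper torsion subvariety of $\AAA_s$.

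\emph{Step 2. An inequality for the rank.}
Let $\rho$ be the rank of $(\alpha_v,\xi)$ on $T_y\YYY$, which is also its rank
on $T_{y'}U'$. Let $\Lambda$ be the complex affine subspace
\[
\Lambda:=\{(z,\tau)\mid \tau v=\tau(y')v,\ z=w'(y')+\tau\,w(y')\}.
\]
The fiber of $\Phi$ through $y'$ is $U'\cap\Lambda$. By (a), near $y'$ it is a
connected complex submanifold $Z$ of codimension $\rho$ in $U'$.

Let $c$ be the codimension of $u(Z)^{\Zar}$ in $\YYY'$, and let $W$ be as in
Theorem~\ref{thm:AS}. Let $P$ be a branch at $y'$ of
$U'\cap u^{-1}(u(Z)^{\Zar})$ containing the germ of $Z$; it has codimension $c$
in $U'$. Let $\widetilde W$ be a component of $u^{-1}(W)$ containing $P$.
Theorem~\ref{thm:AS}\,(1) gives
\[
\rho-c=\dim u(Z)^{\Zar}-\dim Z\geq\dim W-\dim Z^{\Zar}.
\]
Near $y'$, the irreducible variety $Z^{\Zar}$ is contained in
$\widetilde W\cap\Lambda$. Its dimension is thus at most that of
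$T_{y'}\widetilde W\cap\Ker(\alpha_v,\xi)$, and hence
\[
\rho\geq c+\rk\bigl((\alpha_v,\xi)|_{T_{y'}\widetilde W}\bigr).
\]

In Theorem~\ref{thm:AS}\,(2) we may take $W_0'$ normal. The germ of
$\widetilde W$ at $y'$ comes from a germ of $\BBB'+\varsigma+\varsigma_0$ lying
over some point $s'\in W_0'$. Put $B_s:=\BBB'_{s'}\subset\AAA_s$. Then
$T_{y'}\widetilde W$ contains the vertical subspace $\Lie B_s$, on which
$\alpha_v$ is zero and $\xi$ is injective. We conclude that
\begin{equation}\label{eq:rho}
\rho\geq c+\dim B_s+\rk\bigl(\alpha_v|_{T_{y'}\widetilde W}\bigr).
\end{equation}

\emph{Step 3. Conclusion.}
Suppose that $B_s=\AAA_s$. The Zariski tangent space of $P$ at $y'$ is contained
in $T_{y'}\widetilde W$ and has codimension at most $c$ in $T_{y'}U'$. So the
last term of \eqref{eq:rho} is at least $r-c$, and $\rho\geq r+g$.

Suppose that $B_s\neq\AAA_s$. By (b), $B_s$ is the fiber of some $\BBB$, with
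generic fiber $B$. Let $C\times W_0'$ be the constant abelian subscheme
containing $\varsigma_0$. The torsion subvariety $\varsigma(s')+B_s+C$ contains
$y$, so $B_s+C=\AAA_s$. Thus $\mathfrak{A}_{W_0'}/\BBB'$ is a quotient of a
constant abelian scheme, and its periods are locally constant. Now $\BBB$ near
$s$ and $\BBB'$ near $s'$ are defined by the same sublattice $H_1(B_s,\ZZ)$.
Therefore the periods of $\AAA/\BBB$ are constant on the germ $\iota^{-1}(P)$,
and so is $q_B\circ\pi$. This germ has codimension $c$ in $U$, so (d) gives
$c\geq\Var(A/B)$. By \eqref{eq:rho},
\[
\rho\geq\Var(A/B)+g-\dim(A/B)\geq\ex(A)+g .
\]
In both cases $\rho\geq r+\kappa$.
\end{proof}

\subsection{The key inequality}

\begin{Theorem}\label{thm:gap}
Assume that $\kappa=g$, or that $\kappa\geq1$ and $\dim Y=0$. Then
$j:=\dim\YYY-r-\kappa$ is non-negative, and
\[
\langle\LLL^{\kappa}H^{j}\rangle_{\YYY}\geq1 .
\]
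\end{Theorem}

\begin{proof}
Take $y$ and $v$ as in Proposition~\ref{prop:rank}; it shows that $j\geq0$. We
claim that the non-negative form $\sigma_r\wedge\omega^\kappa\wedge\eta^j$ on
$\YYY$ is positive at $y$.

The subspace $\Ker\alpha_v\subset T_y\YYY$ has dimension $\kappa+j$, and we can
find $\kappa$ components of $\xi$ which are linearly independent on it. Let
$J\subset\Ker\alpha_v$ be their common kernel, of dimension $j$. Then $d\pi$ is
injective on $J$. Indeed, if $\kappa=g$, this holds because $\xi$ is injective
on vertical vectors; if $\dim Y=0$, it holds because $\pi|_{\YYY}$ is \'etale at
$y$. So $\eta$ is positive definite on $J$, and $\omega^\kappa\wedge\eta^j$ is a
positive volume form on $\Ker\alpha_v$. This proves the claim if $r=0$. If
$r>0$, choose $\ell$ with $v=\Omega\bar\ell$. By Lemma~\ref{lem:levi}, the form
$\gamma^{g-1+r}\wedge\omega^\kappa\wedge\eta^j$ on $\PP\times_S\YYY$ is positive
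at $(y,[\ell])$. It is non-negative everywhere, and the claim follows by
integration along the fiber.

Let $S_1$ be a relatively compact open neighborhood of $\pi(y)$ in $S$. As
$\phi$ is a K\"ahler form on $\AAA$, we have $\phi\geq\epsilon\omega$ over $S_1$
for some $\epsilon>0$. Then $[n]^*\phi\geq\epsilon n^2\omega$ over $S_1$, and
Lemma~\ref{lem:numbers}\,(1) gives
\[
\langle(n^2\LLL+H)^\kappa H^j\rangle_{\YYY}\geq(\epsilon n^2)^\kappa
\int_{\YYY\cap\pi^{-1}(S_1)}\sigma_r\wedge\omega^\kappa\wedge\eta^j .
\]
The last integral is positive. Letting $n\to\infty$, we find that the integer
$\langle\LLL^\kappa H^j\rangle_{\YYY}$ is positive.
\end{proof}

\section{Multiplicities at generating points}\label{sec:mult}

For a section $F$ of a line bundle on $\AAA$ and $x\in A(\Kbar)$, we write
$\mult_xF$ for the order of vanishing at $x$ of $F$ on $A_{\Kbar}$.

\subsection{An upper bound independent of the degree}

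\begin{Theorem}\label{thm:mult}
Assume that $\kappa=g$. Then there exists an integer $R_0$ with the following
property. For all integers $a,b\geq1$, every non-zero
$F\in H^0(\AAA,a\LLL+bH)$, and every $x\in A(\Kbar)$ which generates $A$, we have
\[
\mult_xF\leq R_0\,b .
\]
\end{Theorem}

\begin{proof}
Put $c_2:=\max\{1,\langle\LLL^gH^{m-r}\rangle_{\AAA}\}$, fix an integer
$Q>1+(c_1+2)c_2$, and let $R_0:=Q^g$. Suppose that $\mult_xF>R_0b$.

For $0\leq i\leq g$, let $Z_i\subsetneq A$ be the closed subset where $F$ has
multiplicity greater than $Q^ib$. Then $Z_0\supset\dots\supset Z_g\ni x$. The
$g+1$ dimensions of these sets at $x$ lie between $0$ and $g-1$, so two
consecutive ones are equal. Hence there are $i<g$ and an integral closed
$K$-subscheme $Y\ni x$ which is an irreducible component of both $Z_i$ and
$Z_{i+1}$. Put $\mu:=Q^ib$ and $c:=\codim Y\geq1$. Let $\YYY$ be the closure of
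$Y$ in $\AAA$. By Theorem~\ref{thm:gap}, we have $j:=m-r-c\geq0$ and
\begin{equation}\label{eq:gapY}
\langle\LLL^gH^j\rangle_{\YYY}\geq1 .
\end{equation}

Let $\theta$ run through a basis of $H^0(\Abar,M)$. If $G$ is a section of
$a'\LLL+b'H$ on $\AAA$, then $\theta^{a'+1}\nabla_l(G/\theta^{a'})$ is a regular
section of $(a'+1)\LLL+(b'+c_1+1)H$, because in a local trivialization it equals
$\theta\nabla_lG-a'G\nabla_l\theta$. It follows that the expressions
\[
f_0^{\mu-|I|}\,\theta^{a+\mu}\,\nabla^I(F/\theta^a)\qquad(|I|\leq\mu)
\]
are regular sections on $\AAA$ of
\[
N:=(a+\mu)\LLL+(b+(c_1+1)\mu)H .
\]
Let $\Sigma$ be their $\CC$-span. The common zero set of $\Sigma$ on $A$ is
$Z_i$. Since $Y\subset Z_{i+1}$, every element of $\Sigma$ vanishes along $Y$ to
order at least $(Q-1)\mu$.

We define effective cycles $\ZZZ_0,\dots,\ZZZ_c$ on $\AAA$, with $\ZZZ_l$ of
codimension $l$ and all of its components containing $\YYY$. Put
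$\ZZZ_0:=\AAA$. For $1\leq l\leq c$, the components of $\ZZZ_{l-1}$ contain
$\YYY$ strictly. As $Y$ is a component of $Z_i$, a general $G_l\in\Sigma$
vanishes identically on none of them. Let $\ZZZ_l$ be obtained from
$\dv(G_l)\cdot\ZZZ_{l-1}$ by discarding the components which do not contain
$\YYY$. Then $\ZZZ_c=e\,\YYY$, where $e$ is the intersection multiplicity of
$G_1,\dots,G_c$ along $Y$. We have $e\geq((Q-1)\mu)^c$ by
\cite[\S\,12.4]{fulton}.

By Lemma~\ref{lem:numbers}\,(2), the discarded components have non-negative
intersection numbers. So $\langle N^{c-l}\LLL^gH^j\rangle_{\ZZZ_l}$ does not
increase with $l$. Together with \eqref{eq:gapY} and
Lemma~\ref{lem:numbers}\,(3), this gives
\begin{align*}
((Q-1)\mu)^c\leq e\,\langle\LLL^gH^j\rangle_{\YYY}
&\leq\langle N^c\LLL^gH^j\rangle_{\AAA}\\
&=(b+(c_1+1)\mu)^c\,\langle\LLL^gH^{m-r}\rangle_{\AAA}.
\end{align*}
Note that $a$ has disappeared. Since $b\leq\mu$, we get $Q-1\leq(c_1+2)c_2$,
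contrary to the choice of $Q$.
\end{proof}

\subsection{Sections attached to a small point}

The next proposition needs no assumption on the moduli of $A$.

\begin{Proposition}\label{prop:siegel}
For each integer $R\geq1$ there exists $c_3\geq1$ with the following property.
Let $x\in A(\Kbar)$ be a zero of a non-zero section $f\in H^0(A,tL)$ defined
over $K$, and let $n$ be a positive integer with
\[
n^2\geq c_3t\qquad\text{and}\qquad n^2\hat h(x)\leq1 .
\]
Then for all large $b$ there is a non-zero
$F\in H^0(\Abar_n,b(M_1+M_n))$ such that $\mult_xF\geq Rb$.
\end{Proposition}

\begin{proof}
Put $a:=b(n^2+1)$ and $\chi:=h^0(A,L)$. We take $c_3\geq R$, so that $a>Rbt$.
The sheaf $\VVV:=\pi_*(a\LLL+2bH)$ on $S$ is locally free of rank $\chi a^g$.
Let $\VVV'\subset\VVV$ be the subsheaf of sections with multiplicity at least
$Rb$ at $x$. Its generic fiber contains $f^{Rb}H^0(A,(a-Rbt)L)$, and hence
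\[
\rk(\VVV/\VVV')\leq\chi\bigl(a^g-(a-Rbt)^g\bigr)
\leq\chi gRt\,(2n^2)^{g-1}b^g .
\]

Let $D:=[K(x):K]$, and let $\CCC_n$ be the closure of $x$ in $\Abar_n$. Choose a
point $s\in S$ near which $\VVV/\VVV'$ is locally free and $\CCC_n\to\Sbar$ is
finite \'etale. Fix an integer
\[
c_4>2+2c_0+Rc_1H^m .
\]
We require the image of $F$ in $\VVV/\VVV'$ to vanish to order at least $c_4b$
at $s$. This imposes at most
\[
\chi gRt\,(2n^2)^{g-1}c_4^m\,b^{m+g}
\]
linear conditions over $\CC$. On the other hand, $M_1+M_n$ is ample and
\[
(M_1+M_n)^{m+g}\geq M_n^g\cdot M_1^m\geq2^{-m}M_n^g\cdot H^m\geq2^{-m}n^{2g}.
\]
By the asymptotic Riemann--Roch theorem, a non-zero solution $F$ exists for all
large $b$, provided that $c_3>2^{m+g-1}(m+g)!\,\chi gRc_4^m$.

Suppose that $\mult_xF<Rb$. Choose $I$ with $|I|=\mult_xF$ such that
$\nabla^IF$ does not vanish at $x$. All derivatives of $F$ of lower order vanish
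on $\CCC_n$. By \eqref{eq:derivation} and the Leibniz rule, the restrictions of
$\nabla^IF$ to $\CCC_n$, computed in local trivializations, glue to a non-zero
section $G$ of $b(M_1+M_n)+|I|c_1H$ on $\CCC_n$.

Near $s$ we can write $F=F'+\sum f_iF_i$, where $F'$ is a section of $\VVV'$,
the $F_i$ are sections of $\VVV$, and the functions $f_i$ vanish to order at
least $c_4b$ at $s$. Since $\nabla^I$ is $\OO_S$-linear and $|I|<Rb$, the
section $G$ vanishes to order at least $c_4b$ at each of the $D$ points of
$\CCC_n$ over $s$. The effective divisor $\pi_*\dv(G)$ on $\Sbar$ thus has
multiplicity at least $Dc_4b$ at $s$. This multiplicity is at most its degree
with respect to the very ample class $H$. Using \eqref{eq:height}, we obtain
\[
Dc_4b\leq D\bigl(b\,h(x)+b\,h(nx)+|I|c_1H^m\bigr)
\leq Db\,(2+2c_0+Rc_1H^m),
\]
contrary to the choice of $c_4$.
\end{proof}

\section{Main results}\label{sec:main}

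Recall from \eqref{eq:kappa} that $\kappa\geq\min\{g,\ex(A)\}$, and that
$\kappa=\min\{g,\ex(A)+g\}$ if $A$ has a complete model.

\subsection{The bound by the obstruction index}

\begin{Theorem}\label{thm:main}
Assume that $\ex(A)\geq g$, or that $A$ has a complete model and
$\ex(A)\geq0$. Then there exists $c>0$ such that
$\hat h_L(x)\geq c/\delta_L(x)$ for every $x\in A(\Kbar)$ which generates $A$.
\end{Theorem}

\begin{proof}
In both cases $\kappa=g$. Let $V\ni x$ attain the minimum defining
$\delta_L(x)$, and put $d:=\dim V$ and $t:=\lceil g\,\delta_L(x)\rceil$. Embed
$A$ by $L$. By Chardin's bound \cite{chardin}, the Hilbert function of $V$ in
degree $t$ is at most $\deg_LV\cdot\binom{t+d}{d}$. That of $A$ is at least
\[
\binom{t+g}{g}>\Bigl(\frac tg\Bigr)^{g-d}\binom{t+d}{d}
\geq\deg_LV\cdot\binom{t+d}{d}.
\]
Hence a non-zero section of $tL$, defined over $K$, vanishes on $V$ and in
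particular at $x$.

Let $R_0$ be as in Theorem~\ref{thm:mult}, and let $c_3$ be given by
Proposition~\ref{prop:siegel} for $R:=2R_0+1$. Let $n$ be the least positive
integer with $n^2\geq c_3t$, so that $n^2\leq4c_3t$. If $n^2\hat h(x)\leq1$,
then Proposition~\ref{prop:siegel} gives a non-zero section of
$b(n^2+1)\LLL+2bH$ on $\AAA$ whose multiplicity at $x$ exceeds $R_0\cdot2b$.
Theorem~\ref{thm:mult} excludes this. Therefore
\[
\hat h(x)>\frac1{4c_3t}\geq\frac1{8gc_3\,\delta_L(x)} ,
\]
and we conclude by the comparison of heights in \S\,\ref{subsec:models}.
\end{proof}

This proves Theorem~\ref{intro:main}.

\begin{proof}[Proof of Corollary~\ref{intro:bogomolov}]
Every $x\in X(\Kbar)$ has $\delta_L(x)\leq(\deg_LX)^{1/\codim X}$. As $A$ is
simple, every non-torsion point generates it. By Theorem~\ref{thm:main}, the set
in question consists of torsion points. It is finite by Raynaud's theorem
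\cite{raynaud}, because $X$ contains no torsion subvariety of positive
dimension.
\end{proof}

\subsection{The bound by the degree}

Here the constant is an explicit intersection number on $\Sbar$. Siu's
inequality is applied on the graph of $[n]$, as in \cite{DGH}.

\begin{Theorem}\label{thm:degree}
Assume that $\kappa\geq1$, and put $c_5:=s_r(E)\cdot H^{m-r}$. Then every
$x\in A(\Kbar)$ which generates $A$ satisfies
\[
c_5\,[K(x):K]\,\Bigl(\frac{m\,\hat h(x)}{H^m}\Bigr)^{\kappa}\geq1 .
\]
\end{Theorem}

\begin{proof}
Let $D:=[K(x):K]$, and let $\YYY$ and $\CCC_n$ be the closures of $x$ in $\AAA$
and in $\Abar_n$. Take a rational number $t>m\,h(nx)/H^m$. By
\eqref{eq:height}, we have $(tH)^m>m\,(tH)^{m-1}\cdot M_n$ on $\CCC_n$. Since $H$
and $M_n$ are nef, Siu's inequality \cite[Theorem~2.2.15]{lazarsfeld} shows that
$tH-M_n$ is big on $\CCC_n$. A positive multiple of $tH-(n^2\LLL+H)$ thus has a
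non-zero section on $\YYY$. Applying Lemma~\ref{lem:numbers}\,(2) to its
divisor, we get
\[
\langle(n^2\LLL+H)^{i+1}H^{m-r-i-1}\rangle_{\YYY}
\leq t\,\langle(n^2\LLL+H)^{i}H^{m-r-i}\rangle_{\YYY}
\]
for $0\leq i<\kappa$. Moreover $\langle H^{m-r}\rangle_{\YYY}=c_5D$. With
Theorem~\ref{thm:gap}, it follows that
\[
n^{2\kappa}\leq\langle(n^2\LLL+H)^{\kappa}H^{m-r-\kappa}\rangle_{\YYY}
\leq t^\kappa c_5D .
\]
Let $t$ decrease to $m\,h(nx)/H^m$, divide by $n^{2\kappa}$, and let
$n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:degree}]
After a finite extension of $K$, there is an isogeny
$A\to A_1\times\dots\times A_l$ over $K$ with simple factors $A_i$. For a
non-empty subset $J\subset\{1,\dots,l\}$, let
$\psi_J:A\to A_J:=\prod_{i\in J}A_i$ be the induced homomorphism, and fix an even
ample line bundle $L_J$ on $A_J$. There is a constant $c_6$ with
$\hat h_{L_J}\circ\psi_J\leq c_6\hat h_L$ for all $J$, and the degree of
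$\psi_J(x)$ is at most that of $x$.

(1) The smallest torsion subvariety containing $x$ is a translate of an abelian
subvariety $B\neq0$. By Poincar\'e's reducibility theorem, we can choose $J$
such that $\psi_J|_B$ is an isogeny. Then $\psi_J(x)$ generates $A_J$, and we
have $\dim A_J=g(x)$ and $\ex(A_J)\geq\ex(A)$. The assertion follows from
Theorem~\ref{thm:degree} for the finitely many $A_J$.

(2) Some $\psi_{\{i\}}(x)$ is non-torsion, so it generates $A_i$. Since
$\ex(A_i)\geq1$, Theorem~\ref{thm:degree} applies to $A_i$.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

\begin{Example}
Theorem~\ref{intro:main} applies to the following abelian varieties.
\begin{enumerate}
\item The generic fiber over any subvariety of dimension at least $2g$ of a
moduli space of polarized abelian varieties of dimension $g$, provided that one
fiber is simple.
\item The generic principally polarized abelian variety and the generic Jacobian
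of dimension $g\geq3$. They have $g(g+1)/2$ and $3g-3$ moduli.
\item The generic abelian variety with an action of an imaginary quadratic field
of signature $(a,b)$, where $a,b\geq4$. It has dimension $a+b$ and $ab$ moduli.
\item The power $A^n$ of a simple abelian variety with $\Var(A)\geq2n\dim A$.
\end{enumerate}
For the generic hyperelliptic Jacobian of dimension $g\geq2$, which has $2g-1$
moduli, Theorem~\ref{intro:degree} gives the exponent $1/(g-1)$.
\end{Example}

\begin{Remark}\label{rem:optimal}
Let $x$ generate $A$, and let $nx_n=x$. Then $x_n$ generates $A$, and
\[
\hat h_L(x_n)=n^{-2}\hat h_L(x),\qquad
\delta_L(x_n)\leq[K(x_n):K]^{1/g}\leq n^2[K(x):K]^{1/g}.
\]
So Theorem~\ref{intro:main} is optimal up to the value of $c$. The same holds
for Corollary~\ref{intro:bogomolov} in each codimension, as one sees from the
components of $[n]^{-1}X$.
\end{Remark}

\begin{Remark}\label{rem:limit}
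The method spends $r$ dimensions of the base on the Segre class and needs one
more dimension for each power of $\LLL$. If $\mathfrak{B}$ is a curve and $A$ is
degenerate at some place, then $r=1$ and no dimension is left. This case of
Conjecture~\ref{conj} lies outside the reach of our argument, as do its
analogues over number fields and in positive characteristic.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{ACZ}
Y. Andr\'e, P. Corvaja and U. Zannier,
The Betti map associated to a section of an abelian scheme,
Invent. Math. 222 (2020), 161--202.

\bibitem{CMOP}
S. Canning, S. Molcho, D. Oprea and R. Pandharipande,
Tautological projection for cycles on the moduli space of abelian varieties,
arXiv:2401.15768.

\bibitem{CGHX}
S. Cantat, Z. Gao, P. Habegger and J. Xie,
The geometric Bogomolov conjecture,
Duke Math. J. 170 (2021), 247--277.

\bibitem{CKS}
E. Cattani, A. Kaplan and W. Schmid,
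Degeneration of Hodge structures,
Ann. of Math. 123 (1986), 457--535.

\bibitem{chardin}
M. Chardin,
Une majoration de la fonction de Hilbert et ses cons\'equences pour
l'interpolation alg\'ebrique,
Bull. Soc. Math. France 117 (1989), 305--318.

\bibitem{DH}
S. David and M. Hindry,
Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de
type C.M.,
J. Reine Angew. Math. 529 (2000), 1--74.

\bibitem{deligne}
P. Deligne,
Le lemme de Gabber,
Ast\'erisque 127 (1985), 131--150.

\bibitem{DGH}
V. Dimitrov, Z. Gao and P. Habegger,
Uniformity in Mordell--Lang for curves,
Ann. of Math. 194 (2021), 237--298.

\bibitem{faltings}
G. Faltings,
Diophantine approximation on abelian varieties,
Ann. of Math. 133 (1991), 549--576.

\bibitem{FC}
G. Faltings and C.-L. Chai,
Degeneration of abelian varieties,
Springer-Verlag (1990).

\bibitem{fulton}
W. Fulton,
Intersection theory, second edition,
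Springer-Verlag (1998).

\bibitem{gaoAPZ}
Z. Gao,
A special point problem of Andr\'e--Pink--Zannier in the universal family of
abelian varieties,
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 17 (2017), 231--266.

\bibitem{gaoAS}
Z. Gao,
Mixed Ax--Schanuel for the universal abelian varieties and some applications,
Compos. Math. 156 (2020), 2263--2297.

\bibitem{gaobetti}
Z. Gao,
Generic rank of Betti map and unlikely intersections,
Compos. Math. 156 (2020), 2469--2509.

\bibitem{GH}
Z. Gao and P. Habegger,
Heights in families of abelian varieties and the geometric Bogomolov conjecture,
Ann. of Math. 189 (2019), 527--604.

\bibitem{gubler}
W. Gubler,
The Bogomolov conjecture for totally degenerate abelian varieties,
Invent. Math. 169 (2007), 377--400.

\bibitem{HS}
M. Hindry and J. H. Silverman,
On Lehmer's conjecture for elliptic curves,
S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989,
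Progr. Math. 91, Birkh\"auser (1990), 103--116.

\bibitem{kollar}
J. Koll\'ar,
Subadditivity of the Kodaira dimension: fibers of general type,
Algebraic geometry, Sendai, 1985,
Adv. Stud. Pure Math. 10 (1987), 361--398.

\bibitem{lazarsfeld}
R. Lazarsfeld,
Positivity in algebraic geometry I,
Springer-Verlag (2004).

\bibitem{LLY}
A. Lin, F. Lu and J. W. Yap,
Uniform height gaps in arbitrary characteristics,
arXiv:2610.11905.

\bibitem{looper}
N. R. Looper,
Arakelov--Green's functions for dynamical systems on projective varieties,
arXiv:2404.06981.

\bibitem{LS}
N. R. Looper and J. H. Silverman,
A Lehmer-type height lower bound for abelian surfaces over function fields,
arXiv:2108.09577.

\bibitem{masser}
D. W. Masser,
Small values of the quadratic part of the N\'eron--Tate height on an abelian
variety,
Compositio Math. 53 (1984), 153--170.

\bibitem{mok87}
N. Mok,
Uniqueness theorems of Hermitian metrics of seminegative curvature on quotients
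of bounded symmetric domains,
Ann. of Math. 125 (1987), 105--152.

\bibitem{mourougane}
C. Mourougane,
Computations of Bott--Chern classes on $\PP(E)$,
Duke Math. J. 124 (2004), 389--420.

\bibitem{mumford}
D. Mumford,
Hirzebruch's proportionality theorem in the non-compact case,
Invent. Math. 42 (1977), 239--272.

\bibitem{philippon}
P. Philippon,
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs,
Bull. Soc. Math. France 114 (1986), 355--383.

\bibitem{raynaud}
M. Raynaud,
Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion,
Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser (1983), 327--352.

\bibitem{schmid}
W. Schmid,
Variation of Hodge structure: the singularities of the period mapping,
Invent. Math. 22 (1973), 211--319.

\bibitem{ullmo}
E. Ullmo,
Positivit\'e et discr\'etion des points alg\'ebriques des courbes,
Ann. of Math. 147 (1998), 167--179.

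\bibitem{XY}
J. Xie and X. Yuan,
Geometric Bogomolov conjecture in arbitrary characteristics,
Invent. Math. 229 (2022), 607--637.

\bibitem{yamaki}
K. Yamaki,
Strict supports of canonical measures and applications to the geometric
Bogomolov conjecture,
Compos. Math. 152 (2016), 997--1040.

\bibitem{zhang}
S. Zhang,
Equidistribution of small points on abelian varieties,
Ann. of Math. 147 (1998), 159--165.

\end{thebibliography}
\end{document}
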